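\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\norm}[1]{\left\| {#1} \right\|}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The DS II Equation in the Maximal Strichartz Class]{Global Well-Posedness and Scattering for the Defocussing Davey-Stewartson II Equation in the Maximal Strichartz Class}
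\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the defocussing Davey-Stewartson II equation has a solution in $L^4(I\times\bbC)$ if and only if the linear equation with the same initial data has one. The time interval $I$ is arbitrary, and the data may be a tempered distribution of any size and of infinite mass. The solution is controlled by the $L^4$ norm of the linear solution alone. For $I=\bbR$, the scattering transform extends to a homeomorphism of this class of data and gives the large-time asymptotics. These results extend Perry's well-posedness theorem in $H^{1,1}$ and the $L^2$ theory of Nachman, Regev, and Tataru.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to find all initial data for which the defocussing Davey-Stewartson II (DS II) equation
\begin{align}
\label{DSII}
iu_t+2\left(\dbar^2+\partial^2\right)u+(g+\overline g)u&=0,\\
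\nonumber
\dbar g+\partial\left(|u|^2\right)&=0
\end{align}
has a solution with finite $L^4$ norm in space and time. We identify $z=x_1+ix_2$ with $x=(x_1,x_2)$, and write $\partial=\frac12(\partial_1-i\partial_2)$ and $\dbar=\frac12(\partial_1+i\partial_2)$.

Let $\Box=2(\dbar^2+\partial^2)=\partial_1^2-\partial_2^2$ and $S(t)=e^{it\Box}$. Let $E$ be the Fourier multiplier with symbol $-2(\xi_1^2-\xi_2^2)/|\xi|^2$, so that $g+\overline g=E|u|^2$. The Cauchy problem for \eqref{DSII} is the integral equation
\begin{equation}
\label{DSII.int}
u(t)=S(t)u_0+i\int_0^tS(t-s)\calN(u(s))\,ds,\qquad \calN(u)=u\,E|u|^2.
\end{equation}
Since the work of Ghidaglia and Saut \cite{GS}, this equation has been studied in the Strichartz space $L^4(I\times\bbC)$. Here and below, $I$ is a closed interval of positive length, bounded or not, which contains $0$. If $u\in L^4(I\times\bbC)$, the Strichartz estimates show that the integral in \eqref{DSII.int} belongs to $L^4(I\times\bbC)\cap C(I,L^2(\bbC))$. A solution in $L^4(I\times\bbC)$ can therefore exist only if $u_0$ lies in the space
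\[
X(I)=\left\{u_0\in\calS'(\bbC):\ \norm{u_0}_{X(I)}:=\norm{S(t)u_0}_{L^4(I\times\bbC)}<\infty\right\}.
\]
We will prove that this necessary condition is also sufficient.

\begin{theorem}
\label{thm:global}
Let $u_0\in\calS'(\bbC)$. Equation \eqref{DSII.int} has a solution $u\in L^4(I\times\bbC)$ if and only if $u_0\in X(I)$. The solution is unique, and $u(t)-S(t)u_0\in C(I,L^2(\bbC))$.

Moreover, there is a function $F:[0,\infty)\to[0,\infty)$, independent of $I$, such that any two solutions with $\norm{u_0}_{X(I)},\norm{u_0'}_{X(I)}\le A$ satisfy
\begin{multline}
\label{main.est}
\norm{u-u'}_{L^4(I\times\bbC)}+\sup_{t\in I}\norm{u(t)-u'(t)-S(t)(u_0-u_0')}_2\\
\le F(A)\norm{u_0-u_0'}_{X(I)}.
\end{multline}
In particular, $\norm{u}_{L^4(I\times\bbC)}\le AF(A)$.
\end{theorem}

We write $X=X(\bbR)$, so that $H^{1,1}(\bbC)\subset L^2(\bbC)\subset X$. The inverse scattering method extends to the whole of $X$. We use the normalization of Perry \cite{Perry}. Let $e_k(z)=e^{\overline k\overline z-kz}$ and $h(z)=\Real(z^2)$, and let $dA$ be Lebesgue measure. For $u\in\calS(\bbC)$ one solves the $\dbar$-problems
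\begin{equation}
\label{m.dbar}
\dbar m_\pm=\pm\tfrac12e_ku\,\overline{m_\pm},\qquad \lim_{|z|\to\infty}m_\pm(z,k)=1,
\end{equation}
and defines the direct and inverse scattering maps by
\begin{equation}
\label{R}
(\calR u)(k)=\frac1{2\pi}\int e_ku\left(\overline{m_+}+\overline{m_-}\right)dA,
\qquad \calI r=\overline{\calR\overline r}.
\end{equation}
The linearization of $\calR$ at zero is the unitary Fourier transform $(\calF u)(k)=\pi^{-1}\int e_ku\,dA$. We have $S(t)=\calF^{-1}e^{4ith}\calF$, and for Schwartz data the solution of \eqref{DSII} is
\begin{equation}
\label{ISM}
u(t)=\calI\left(e^{4ith}\,\calR u_0\right).
\end{equation}

\begin{theorem}
\label{thm:lip}
The maps $\calR$ and $\calI$ extend from the dense subspace $\calS(\bbC)$ to mutually inverse maps of $X$ onto itself, which are Lipschitz continuous on bounded sets. The differences $\calR-\calF$ and $\calI-\calF^{-1}$ map $X$ into $L^2(\bbC)$, and are also Lipschitz continuous on bounded sets. Formula \eqref{ISM} holds for every $u_0\in X$.
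\end{theorem}

\begin{theorem}
\label{thm:asy}
Let $u_0\in X$ and $v(t)=S(t)\calF^{-1}\calR u_0$. Then $u(t)-v(t)\in L^2(\bbC)$ for every $t$, and
\[
\lim_{t\to\pm\infty}\norm{u(t)-v(t)}_2=0.
\]
\end{theorem}

The next three remarks give examples of admissible data of infinite mass. The first two use the bilinear estimate
\begin{equation}
\label{bilinear}
\norm{S(t)f_1\,S(t)f_2}_{L^2(\bbR\times\bbC)}^2\lesssim (N/L)\norm{f_1}_2^2\norm{f_2}_2^2,
\end{equation}
which holds if the Fourier support of $f_1$ has diameter $O(N)$ and lies at distance at least $L$ from that of $f_2$ (see \cite{Bourgain} and \cite[\S2]{DMPS}).

\begin{remark}
Let $f_N$ be the dyadic Littlewood-Paley pieces of $f$. The square function estimate and \eqref{bilinear} give
\[
\norm f_X^4\lesssim\sum_{N\le L}\frac NL\norm{f_N}_2^2\norm{f_L}_2^2\lesssim\sum_N\norm{f_N}_2^4.
\]
Thus $L^2\subset\dot B^0_{2,q}\subset X$ for $2\le q\le4$. By Theorems \ref{thm:global} and \ref{thm:asy}, equation \eqref{DSII} is globally well-posed and scatters in each of these critical Besov spaces, for data of any size.
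\end{remark}

\begin{remark}
Let $u_0=\phi(x)\sum_{n\in\mathbb Z^2}\omega_nc_ne^{in\cdot x}$, where $0\ne\widehat\phi\in C_0^\infty$ and the $\omega_n$ are independent standard Gaussians. By \eqref{bilinear} and the discrete Hardy-Littlewood-Sobolev inequality,
\[
\mathbb E\norm{u_0}_X^4\lesssim\sum_{n,m}\frac{|c_n|^2|c_m|^2}{1+|n-m|}\lesssim\norm c_{\ell^{8/3}}^4.
\]
For any $s>-1/4$, the choice $c_n=(1+|n|)^{-1-s}$ gives data which almost surely belong to $X$ but not to $H^s$.
\end{remark}

\begin{remark}
Interpolation between $L^2$ and $L^\infty$ gives $\norm{S(t)f_N}_4\lesssim(1+|t|N^2)^{1/2}\norm{f_N}_4$. It follows that $W^{s,4}(\bbC)\subset X(I)$ for $s>1$ and every bounded $I$, so these data also have global solutions.
\end{remark}

Beals and Coifman \cite{BC} and Sung \cite{Sung} justified \eqref{ISM} for regular, decaying data, and Brown \cite{Brown} treated small data in $L^2$. Perry \cite{Perry} proved global well-posedness in $H^{1,1}$, and showed that $\norm{u(t)-v(t)}_\infty=o(t^{-1})$ if in addition $u_0\in L^1$. The scattering map was then studied on larger weighted Sobolev spaces by Astala, Faraco, and Rogers \cite{AFR} and by Brown, Ott, and Perry \cite{BOP}. The strongest earlier result known to us is due to Nachman, Regev, and Tataru \cite{NRT}. They proved global well-posedness and scattering in $L^2$, with space-time bounds and Lipschitz constants that depend on the mass. Estimate \eqref{main.est} improves on these bounds even for Schwartz data, since the mass is unbounded on every ball of $X$. As in \cite{NRT}, the uniformity comes from a compactness argument, and we do not obtain an explicit $F$.

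For the cubic Schr\"odinger equation in the plane, small data of infinite mass were treated by Cazenave, Vega, and Vilela \cite{CVV} and by Planchon \cite{Planchon}. On the line, where the cubic equation is subcritical, Vargas and Vega \cite{VV} obtained large global solutions of infinite mass under conditions on space-time norms of the linear solution.

Our proof begins with a splitting of the kind introduced by C.~P.~Calder\'on \cite{Calderon} and Bourgain \cite{Bourgain}. We write $u_0=w_0+v_0$, where $w_0$ is small in $X$ and $v_0\in C_0^\infty$ is large. Perturbation theory around the $L^2$ solution with data $v_0$ does not suffice, because the smallness it requires of $w_0$ depends on $v_0$. The main new estimate, Proposition \ref{prop:R}, is a pointwise bound for $\calR(w_0+v_0)-\calR w_0$ in which the smallness condition on $w_0$ is independent of $v_0$. The defocussing sign enters here: the logarithm of a solution of \eqref{m.dbar} satisfies a $\dbar$-equation whose nonlinearity has modulus one. The pseudoconformal symmetry turns this estimate into a pointwise bound for the difference of two solutions of \eqref{DSII}. Ozawa \cite{Ozawa} used the same symmetry to construct an $L^2$ solution of the focussing equation which blows up, so Theorem \ref{thm:global} is false for that sign.

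The paper is organized as follows. In \S\ref{sec:prelim} we collect the local theory and the symmetries of the equation. In \S\ref{sec:dbar} we prove the estimate for the scattering map, and in \S\ref{sec:exist} we deduce global existence. In \S\ref{sec:uniform} we make the bounds uniform and prove Theorem \ref{thm:global}. Theorems \ref{thm:lip} and \ref{thm:asy} are proved in \S\ref{sec:maps}. Appendix \ref{sec:compact} contains the proof of a compactness lemma.

\section{Preliminaries}
\label{sec:prelim}

\emph{Notation, Besov norms}.
We write $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$, and $a\approx b$ if also $b\lesssim a$. The letters $N$ and $L$ denote numbers in $2^{\mathbb Z}$. Fix a smooth radial function $\varphi$, with values in $[0,1]$, which equals $1$ for $|\xi|\le1$ and $0$ for $|\xi|\ge2$. Let $f_{\le N}$ be the image of $f$ under the multiplier $\varphi(\xi/N)$, and let $f_N=f_{\le N}-f_{\le N/2}$. We use the norms of $\dot B^\sigma_{4,\infty}$ and $\dot B^\sigma_{4/3,1}$,
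\[
[f]_\sigma=\sup_NN^\sigma\norm{f_N}_4,\qquad [f]'_\sigma=\sum_NN^\sigma\norm{f_N}_{4/3}.
\]
They satisfy $[\dbar f]_{\sigma-1}\approx[f]_\sigma$ and $[\dbar f]'_{\sigma-1}\approx[f]'_\sigma$. Expanding $g=\sum g_N$ in $L^4$, we see that
\begin{equation}
\label{pairing}
\left|\int fg\,dA\right|\lesssim[f]_{-\sigma}[g]'_\sigma,\qquad f\in L^{4/3},\ g\in L^4.
\end{equation}
Let $\delta_yf=f(\cdot+y)-f$. For $0<\sigma<1$ and $f\in L^4$ we have the standard equivalences
\begin{equation}
\label{differences}
[f]_\sigma\approx\sup_{y\ne0}\frac{\norm{\delta_yf}_4}{|y|^\sigma},\qquad
[f]'_\sigma\approx\int\frac{\norm{\delta_yf}_{4/3}}{|y|^{\sigma+2}}\,dA(y).
\end{equation}
The function $\Phi(\zeta)=e^{\overline\zeta-\zeta}-1$ is Lipschitz on $\bbC$ and vanishes at $0$. Hence, for the same $\sigma$ and $f$,
\begin{equation}
\label{compose}
[\Phi(f)]_\sigma\lesssim[f]_\sigma,\qquad[\Phi(f)]'_\sigma\lesssim[f]'_\sigma.
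\end{equation}

\emph{Local theory}.
Let $\Gamma H(t)=i\int_{-\infty}^tS(t-s)H(s)\,ds$. The Strichartz estimates (see \cite{GS}) state that
\begin{equation}
\label{strichartz}
\norm f_X\lesssim\norm f_2,\qquad
\norm{\Gamma H}_4+\sup_t\norm{\Gamma H(t)}_2\lesssim\norm H_{4/3}.
\end{equation}
Norms of functions of $(t,z)$ are taken in both variables. Since $E$ is bounded on $L^2$, on any time interval we have
\begin{equation}
\label{cubic}
\norm{\calN(u)-\calN(u')}_{4/3}\lesssim\left(\norm u_4^2+\norm{u'}_4^2\right)\norm{u-u'}_4.
\end{equation}
It is convenient to consider, for an arbitrary source $f\in L^4$, the equation
\begin{equation}
\label{source}
u=f+\Gamma\calN(u).
\end{equation}
The forward Cauchy problem is the case $f=1_{t>0}S(t)u_0$.

\begin{lemma}
\label{lemma:stable}
For each $A\ge0$ there are $C(A),\delta(A)>0$ such that the following hold on any time interval $(-\infty,T)$, $T\le\infty$. Let $u$ solve \eqref{source}, with $\norm u_4\le A$.

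(i) If $u'$ is a solution with source $f'$ and $\norm{u'}_4\le A$, then $\norm{u-u'}_4\le C(A)\norm{f-f'}_4$. In particular, $L^4$ solutions are unique.

(ii) If $\norm{f-f'}_4\le\delta(A)$, there is a solution $u'$ with source $f'$, and $\norm{u'}_4\le A+1$.
\end{lemma}

\begin{proof}
For (i), divide the time axis into $O(1+A^4)$ consecutive intervals $J_1,J_2,\dots$ on which $u$ and $u'$ have norm at most $2\eta$, where $\eta$ is a small absolute constant. Let $y_j$ be the norm of $u-u'$ on $J_j$. By \eqref{strichartz} and \eqref{cubic}, $y_j\le\norm{f-f'}_4+\frac12\sum_{l\le j}y_l$. Hence $y_j\le2^j\norm{f-f'}_4$.

For (ii), choose the intervals so that $u$ has norm at most $\eta$ on each. We construct $u'-u$ on $J_1,J_2,\dots$ in turn, by contraction in the ball of radius $\eta$ of $L^4(J_j\times\bbC)$. The inequality above shows that this is possible as long as $2^j\delta(A)\le\eta$, and that $\sum y_j\le1$ if $\delta(A)$ is small.
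\end{proof}

Taking $u=0$ in (ii), we see that a source of norm at most $\delta(0)$ has a solution of norm at most $1$.

\emph{Schwartz data}.
We use the inverse scattering theory only for Schwartz data, in the following form.

\begin{proposition}
\label{prop:known}
(i) \cite{BC,Sung,Perry} For $u\in\calS(\bbC)$ and $k\in\bbC$, the problems \eqref{m.dbar} have unique continuous solutions. The maps $\calR$ and $\calI$ are mutually inverse bijections of $\calS(\bbC)$. For $u_0\in\calS(\bbC)$, the function \eqref{ISM} solves \eqref{DSII.int}.

(ii) \cite[Theorems 1.4 and 1.6]{NRT} This solution belongs to $L^4(\bbR\times\bbC)$, and $S(-t)u(t)\to\calF^{-1}\calR u_0$ in $L^2(\bbC)$ as $t\to\pm\infty$.
\end{proposition}

\emph{Symmetries}.
Let $G$ be the group generated by constant phases, space-time translations, the dilations $u\mapsto\lambda u(\lambda^2t,\lambda x)$, and the Galilean transformations
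\[
u\mapsto e^{i\xi\cdot x-it(\xi_1^2-\xi_2^2)}u(t,x_1-2t\xi_1,x_2+2t\xi_2).
\]
Its elements are isometries of $L^4(\bbR\times\bbC)$ which preserve the linear equation $(i\partial_t+\Box)f=0$ and commute with $\Gamma\calN$. Equation \eqref{DSII.int} is also invariant under the time reversal $u(t)\mapsto\overline{u(-t)}$.

\begin{lemma}
\label{lemma:dense}
The map $u_0\mapsto S(t)u_0$ identifies $X(I)$ with the space of all $L^4(I\times\bbC)$ solutions of the linear equation. The space $X(I)$ is complete and continuously embedded in $\calS'(\bbC)$, and $C_0^\infty(\bbC)$ is dense in it.
\end{lemma}

\begin{proof}
If $f\in L^4(I\times\bbC)$ solves the linear equation, then $f_t\in L^4(I,W^{-2,4})$. So $f\in C(I,W^{-2,4})$, and $f(0)$ depends continuously on $f$. The inner product of $f(t)$ with $S(t)\phi$ is constant for $\phi\in\calS$, so $f(t)=S(t)f(0)$. This proves everything except density.

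Translations and modulations of $u_0$ correspond to translations and Galilean transformations of $S(t)u_0$. They therefore act isometrically and strongly continuously on $X(I)$. Mollification is an average of small translations. Multiplication by $\varphi(x/R)$, for large $R$, is an average of small modulations against a fixed Schwartz weight of integral one. Both operations thus converge strongly to the identity, and their composition takes values in $C_0^\infty$.
\end{proof}

For $t\ne0$ define unitary operators on $L^2(\bbC)$ by
\[
M_tf=e^{ih/4t}f,\qquad (U_tf)(z)=\frac{e^{ih(z)/4t}}{4|t|}\,f\left(\frac{iz}{4t}\right).
\]
The convolution kernel of $S(t)$ is $(4\pi|t|)^{-1}e^{ih/4t}$. Expanding the square gives
\begin{equation}
\label{fresnel}
S(t)=U_t\calF M_t,
\end{equation}
and this identity extends to $\calS'(\bbC)$. The pseudoconformal symmetry gives a nonlinear version of it.

\begin{lemma}
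\label{lemma:conformal}
Let $0<T<\infty$.

(i) There is an isometry $u\mapsto\tilde u$ of $L^4([0,T]\times\bbC)$ onto $L^4([0,\infty)\times\bbC)$ such that $u$ solves \eqref{DSII.int} with data $u_0$ if and only if $\tilde u$ solves it with data $M_Tu_0$. Also, $\norm{M_Tu_0}_{X([0,\infty))}=\norm{u_0}_{X([0,T])}$.

(ii) If $u_0\in\calS(\bbC)$, then $u(T)=U_T\calR(M_Tu_0)$.
\end{lemma}

\begin{proof}
For $s>0$ put $b=1+s/T$ and $t=s/b$. Then $1/t=1/s+1/T$ and $dt=b^{-2}ds$. Let $Q_s=U_sU_t^{-1}$, that is,
\[
(Q_sf)(z)=b^{-1}e^{ih(z)/4(s+T)}f(z/b).
\]
The map $\tilde u(s)=Q_su(t)$ preserves the $L^4$ norm. Since $M_t=M_sM_T$, formula \eqref{fresnel} gives $Q_sS(t)=S(s)M_T$, which proves the equality of the $X$ norms. Since $E$ commutes with dilations, $\calN(Q_sf)=b^{-2}Q_s\calN(f)$. Hence
\begin{align*}
S(-s)\tilde u(s)&=M_TS(-t)u(t),\\
S(-s)\calN(\tilde u(s))\,ds&=M_TS(-t)\calN(u(t))\,dt,
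\end{align*}
and (i) follows.

For (ii), let $s\to\infty$ in the first of these identities. By uniqueness and Proposition \ref{prop:known}(ii), we get $\calF^{-1}\calR(M_Tu_0)=M_TS(-T)u(T)$. Now apply $U_T\calF$ and use \eqref{fresnel}.
\end{proof}

\section{A Perturbed $\dbar$-Problem}
\label{sec:dbar}

Write $X_+=X([0,\infty))$. In this section we prove the following estimate. It places no restriction on the size of $v$ or on the mass of $w$.

\begin{proposition}
\label{prop:R}
There is an absolute constant $\eps_0>0$ with the following property. If $w\in\calS(\bbC)$ and $\norm w_{X_+}\le\eps_0$, there is a function $n\ge0$ with $\norm n_4\le1$ such that
\[
\left|\calR(w+v)(k)-(\calR w)(k)\right|\lesssim\left(\norm v_1+\norm v_{4/3}\right)(1+n(k))
\]
for all $v\in\calS(\bbC)$ and $k\in\bbC$.
\end{proposition}

We first put \eqref{m.dbar} in logarithmic form, using the similarity principle of Bers and Vekua \cite{Vekua}. Let $q\in\calS(\bbC)$, and let $m$ be the solution of $\dbar m=q\overline m$ which tends to $1$ at infinity. Put $Z=\overline m/m$ where $m\ne0$, and $Z=1$ elsewhere. Let $\ell=(\pi z)^{-1}*(qZ)$. Then $\ell$ belongs to $W^{1,4}(\bbC)$ and vanishes at infinity. The function $me^{-\ell}$ is entire, so $m=e^\ell$ by Liouville's theorem. Therefore
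\begin{equation}
\label{log}
\dbar\ell=qZ,\qquad Z=1+\Phi(\ell),\qquad |Z|=1.
\end{equation}
The functions $z\ell$ and $z(m-1)$ have the same limit at infinity, so
\[
c(q):=\frac1\pi\int qZ\,dA=\frac1\pi\int q\overline m\,dA.
\]
In this notation \eqref{R} reads
\begin{equation}
\label{R.c}
(\calR u)(k)=c\left(\tfrac12e_ku\right)-c\left(-\tfrac12e_ku\right).
\end{equation}

We will measure the small potential in the scale-invariant norm
\[
\norm q_*=\sup_NN^{-1/2}\norm{q_{\le N}}_4+\sup_{N,B}\,(N\rho)^{-1/4}\norm{q_{\le N}}_{L^2(B)},
\]
where $B$ ranges over all discs of radius $\rho\ge1/N$.

\begin{lemma}
\label{lemma:embed}
Let $w\in\calS(\bbC)$. Then $\norm{e_kw}_*\lesssim\norm w_{X_+}$ for all $k$. Moreover,
\[
[e_kw]_{-5/8}\le C\norm w_{X_+}+n(k),
\]
where $n\ge0$ and $\norm n_4\lesssim\norm w_{X_+}$.
\end{lemma}

\begin{proof}
Modulations preserve the $X_+$ norm, so for the first estimate we may take $k=0$. For a test function $\phi$ we have $\langle w_{\le N},\phi\rangle=\langle S(t)w,S(t)\phi_{\le N}\rangle$. Averaging over $0<t<\tau$ gives
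\[
\left|\langle w_{\le N},\phi\rangle\right|\le\tau^{-1/4}\norm w_{X_+}\sup_{0<t<\tau}\norm{S(t)\phi_{\le N}}_{4/3}.
\]
If $\tau=N^{-2}$, the convolution kernel of $\phi\mapsto S(t)\phi_{\le N}$ is bounded in $L^1$. Hence
\begin{equation}
\label{trace}
\norm{w_{\le N}}_4\lesssim N^{1/2}\norm w_{X_+}.
\end{equation}
Next let $\phi$ be supported in a disc $B$ of radius $\rho\ge1/N$, which we may center at $0$, and take $\tau=\rho/N$. For $0<t<\tau$, Plancherel's theorem gives
\[
\norm{\,|x|\,S(t)\phi_{\le N}}_2\lesssim\left(\rho+N^{-1}+tN\right)\norm\phi_2\lesssim\rho\norm\phi_2.
\]
Since $\norm{(1+|x|/\rho)^{-1}}_4\approx\rho^{1/2}$, H\"older's inequality yields $\norm{S(t)\phi_{\le N}}_{4/3}\lesssim\rho^{1/2}\norm\phi_2$. Thus $\norm{w_{\le N}}_{L^2(B)}\lesssim(N\rho)^{1/4}\norm w_{X_+}$, and the first estimate is proved.

It follows that the terms with $N\ge1$ in $[e_kw]_{-5/8}$ are $O(\norm w_{X_+})$. The other terms are bounded by
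\[
n(k)=\sum_{N<1}N^{-5/8}\norm{(e_kw)_N}_4.
\]
Consider the map which takes $f$ to the function $(e_kf)_N(z)$ of $(z,k)$. Its norm is $O(N)$ from $L^2(\bbC)$ to $L^2(\bbC^2)$ and $O(1)$ from $L^\infty(\bbC)$ to $L^\infty(\bbC^2)$. By interpolation,
\[
\int\norm{(e_kf)_N}_4^4\,dA(k)\lesssim N^2\norm f_4^4.
\]
The map $f\mapsto e_{-k}(e_kf)_N$ is a Fourier multiplier, so it commutes with $S(t)$. Applying \eqref{trace} to $(e_kw)_N$ at frequency $2N$, we obtain
\[
\norm{(e_kw)_N}_4^4\lesssim N^2\norm{e_{-k}(e_kw)_N}_{X_+}^4=N^2\int_0^\infty\norm{(e_kS(t)w)_N}_4^4\,dt.
\]
The integral of this quantity in $k$ is $O(N^4\norm w_{X_+}^4)$. Hence $\norm n_4\lesssim\sum_{N<1}N^{3/8}\norm w_{X_+}\lesssim\norm w_{X_+}$.
\end{proof}

Next, we estimate multiplication by $q$. A related use of Besov multiplier estimates appears in \cite[\S2]{NRT}.

\begin{lemma}
\label{lemma:product}
For $q\in\calS(\bbC)$ and $f\in L^4(\bbC)$,
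\begin{align}
\label{prod1}
[qf]_{-1/2}&\lesssim\norm q_*\left(\norm f_\infty+[f]_{1/2}\right),\\
\label{prod2}
[qf]_{-5/8}&\lesssim\norm q_*[f]_{3/8}.
\end{align}
\end{lemma}

\begin{proof}
By considering Fourier supports,
\[
(qf)_N=(q_{\le8N}f_{\le N})_N+\sum_{L>N}(q_{\le8L}f_L)_N.
\]
Let $K_N$ be the convolution kernel of $f\mapsto f_N$. The Cauchy-Schwarz inequality gives
\[
\left|(q_{\le8L}f_L)_N\right|^2\le\left(|K_N|*|q_{\le8L}|^2\right)\left(|K_N|*|f_L|^2\right).
\]
Covering the plane by discs of radius $1/N$ and using the rapid decay of $K_N$, we bound the first factor by $CN^2(L/N)^{1/2}\norm q_*^2$. The second factor has $L^2$ norm $O(\norm{f_L}_4^2)$. Therefore
\[
\norm{(qf)_N}_4\lesssim\norm q_*\Big(N^{1/2}\norm{f_{\le N}}_\infty+N\sum_{L>N}(L/N)^{1/4}\norm{f_L}_4\Big).
\]
For $\sigma>1/4$ the second term in parentheses is $O(N^{1-\sigma}[f]_\sigma)$. Taking $\sigma=1/2$ gives \eqref{prod1}. Taking $\sigma=3/8$ gives \eqref{prod2}, because by Bernstein's inequality
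\begin{equation}
\label{bernstein}
\norm{f_{\le N}}_\infty\lesssim\sum_{L\le N}L^{1/2}\norm{f_L}_4\lesssim N^{1/8}[f]_{3/8}.\qedhere
\end{equation}
\end{proof}

For small $q$, the function $qZ$ in \eqref{log} obeys the same estimates as $q$.

\begin{lemma}
\label{lemma:small}
Let $q\in\calS(\bbC)$, with $\norm q_*$ smaller than a suitable absolute constant, and let $b=qZ$. Then
\begin{align}
\label{b1}
[b]_{-5/8}&\lesssim[q]_{-5/8},\\
\label{b2}
[bg]'_{-3/8}&\lesssim\norm q_*[g]'_{5/8}\qquad\text{for }g\in L^4(\bbC).
\end{align}
\end{lemma}

\begin{proof}
We have $b=\dbar\ell=q+q\Phi(\ell)$ and $|\Phi(\ell)|\le2$. By Lemma \ref{lemma:product} and \eqref{compose},
\[
[\ell]_{1/2}\lesssim\norm q_*\left(1+[\ell]_{1/2}\right),\qquad
[\ell]_{3/8}\lesssim[q]_{-5/8}+\norm q_*[\ell]_{3/8}.
\]
Both norms of $\ell$ are finite because $\ell\in W^{1,4}$, so the last terms can be absorbed. The second inequality then gives \eqref{b1}. The first, with \eqref{differences}, gives $\norm{\delta_yZ}_4\lesssim|y|^{1/2}$.

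Let $f\in L^4$ and choose $N\approx1/|y|$. By \eqref{bernstein},
\[
\norm{\delta_y(Zf)}_4\le\norm{\delta_yf}_4+\norm{f_{\le N}}_\infty\norm{\delta_yZ}_4+2\norm{f-f_{\le N}}_4\lesssim|y|^{3/8}[f]_{3/8}.
\]
Thus $[Zf]_{3/8}\lesssim[f]_{3/8}$. Since $bf=q(Zf)\in L^{4/3}$, estimates \eqref{prod2} and \eqref{pairing} give
\begin{equation}
\label{trilinear}
\left|\int bfg\,dA\right|\lesssim\norm q_*[f]_{3/8}[g]'_{5/8}.
\end{equation}
For $N$ in any finite set, choose $\phi^N$ with $\norm{\phi^N}_4=1$ and $\int(bg)_N\phi^N\,dA=\norm{(bg)_N}_{4/3}$. The function $f=\sum N^{-3/8}(\phi^N)_N$ satisfies $[f]_{3/8}\lesssim1$ and
\[
\int bfg\,dA=\sum N^{-3/8}\norm{(bg)_N}_{4/3}.
\]
Hence \eqref{b2} follows from \eqref{trilinear}.
\end{proof}

We can now add a potential of arbitrary size.

\begin{lemma}
\label{lemma:large}
Let $q,p\in\calS(\bbC)$, with $\norm q_*$ smaller than a suitable absolute constant. Then
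\[
|c(q+p)-c(q)|\lesssim\left(1+[q]_{-5/8}\right)\left(\norm p_1+\norm p_{4/3}\right).
\]
\end{lemma}

\begin{proof}
Let $\ell,Z$ correspond to $q$ and $\tilde\ell,\tilde Z$ to $q+p$. Put $d=\tilde\ell-\ell\in L^4$ and $b=qZ$. Since $\tilde Z=Z(1+\Phi(d))$, subtracting the two equations \eqref{log} gives
\begin{equation}
\label{d}
\dbar d=b\,\Phi(d)+p\tilde Z.
\end{equation}
For any $f$ we have $\norm{f_N}_{4/3}\lesssim\min(N^{1/2}\norm f_1,\norm f_{4/3})$, and hence $[f]'_{-3/8}\lesssim\norm f_1+\norm f_{4/3}$. We apply this first to $\dbar d$, to see that $[d]'_{5/8}$ is finite. We then apply it to $p\tilde Z$, whose modulus is $|p|$. With \eqref{b2} and \eqref{compose}, this gives
\[
[d]'_{5/8}\lesssim\norm q_*[d]'_{5/8}+\norm p_1+\norm p_{4/3}.
\]
Absorbing the first term on the right, we find that
\[
[\Phi(d)]'_{5/8}\lesssim[d]'_{5/8}\lesssim\norm p_1+\norm p_{4/3}.
\]
Finally, $\pi(c(q+p)-c(q))$ is the integral of the right-hand side of \eqref{d}. By \eqref{pairing}, its modulus is at most $C[b]_{-5/8}[\Phi(d)]'_{5/8}+\norm p_1$. The lemma follows from \eqref{b1}.
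\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:R}]
If $\eps_0$ is small, Lemma \ref{lemma:embed} allows us to apply Lemma \ref{lemma:large} with $q=\pm\frac12e_kw$ and $p=\pm\frac12e_kv$, for every $k$. It also gives $[q]_{-5/8}\lesssim1+n(k)$ with $\norm n_4\le1$. Now use \eqref{R.c}.
\end{proof}

\section{Global Existence}
\label{sec:exist}

In this section we combine Proposition \ref{prop:R} with an $L^2$ estimate for the difference of two solutions.

\begin{proposition}
\label{prop:exist}
For every $u_0\in X_+$, equation \eqref{DSII.int} has a solution in $L^4([0,\infty)\times\bbC)$.
\end{proposition}

\begin{proof}
Let $\eps=\min(\eps_0,\delta(0)/2)$. By Lemma \ref{lemma:dense} there is $v_0\in C_0^\infty(\bbC)$ with $\norm{u_0-v_0}_{X_+}<\eps$. Choose $\tau>0$ so that $\norm{v_0}_{X([0,\tau])}\le\eps$.

Let $w_0$ be any Schwartz function with $\norm{w_0}_{X_+}\le\eps$. Let $w$ and $u$ be the solutions on $[0,\infty)$ with data $w_0$ and $w_0+v_0$, and put
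\[
v=u-w,\qquad y=\norm v_{L^4([0,\infty)\times\bbC)},\qquad Y=\sup_{t\ge0}\norm{v(t)}_2.
\]
These quantities are finite by Proposition \ref{prop:known}. We will bound $y$ independently of $w_0$. By Lemma \ref{lemma:stable},
\begin{equation}
\label{start}
\norm w_{L^4([0,\infty)\times\bbC)}\le1,\qquad\norm u_{L^4([0,\tau]\times\bbC)}\le1.
\end{equation}

The difference $v$ satisfies
\[
iv_t+\Box v+v\,E|u|^2=-w\,E\left(|u|^2-|w|^2\right).
\]
The potential $E|u|^2$ is real, so it does not change $\norm{v(t)}_2$. The operator $E$ has norm $2$ on $L^2$, and $\norm{|u|^2-|w|^2}_2\le y(y+2)$. Multiplying the equation by $\overline v$ and integrating the imaginary part, we obtain
\begin{equation}
\label{energy}
Y^2\le\norm{v_0}_2^2+4y^2(y+2).
\end{equation}

On the other hand, Lemma \ref{lemma:conformal} shows that for each $t>0$,
\[
v(t)=U_t\left[\calR(M_tw_0+M_tv_0)-\calR(M_tw_0)\right]
\]
and $\norm{M_tw_0}_{X_+}=\norm{w_0}_{X([0,t])}\le\eps_0$. Since $|M_tv_0|=|v_0|$, Proposition \ref{prop:R} gives
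\[
|v(t,z)|\le\frac Kt\left(1+n_t\left(\frac{iz}{4t}\right)\right),\qquad\norm{n_t}_4\le1,
\]
where $K=C(\norm{v_0}_1+\norm{v_0}_{4/3})$. On the set where $n_t(iz/4t)\le1$ we have $|v|^4\le4K^2t^{-2}|v|^2$. On its complement we have $|v|^4\le16K^4t^{-4}n_t(iz/4t)^4$. Therefore
\[
\norm{v(t)}_4^4\le\left(4K^2Y^2+256K^4\right)t^{-2}.
\]
We integrate this over $t\ge\tau$ and use \eqref{start} on $[0,\tau]$. With \eqref{energy}, the result is
\[
y^4\le16+\tau^{-1}\left(256K^4+4K^2\norm{v_0}_2^2+16K^2y^2(y+2)\right).
\]
The right-hand side is a cubic polynomial in $y$ whose coefficients depend only on $v_0$ and $\tau$. Hence $y\le C(v_0,\tau)$.

Finally, let $w_0$ run through a sequence of Schwartz functions, of norm at most $\eps$, which converges to $u_0-v_0$ in $X_+$. The corresponding solutions $u$ are bounded in $L^4$, so they form a Cauchy sequence by Lemma \ref{lemma:stable}(i). By \eqref{strichartz} and \eqref{cubic}, the limit solves \eqref{DSII.int} with data $u_0$.
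\end{proof}

\section{Uniform Space-Time Bounds}
\label{sec:uniform}

The bound just obtained depends on the profile of $u_0$. In this section we show that it can be taken to depend only on the norm. We use induction on the norm in the manner of Kenig and Merle \cite{KM}, with the $L^4$ norm of the linear solution in place of a conserved quantity.

Let $\calA$ be the set of $f\in L^4(\bbR\times\bbC)$ which, for some initial time $a\in[-\infty,\infty)$, vanish for $t<a$ and solve the linear equation for $t>a$. For each $f\in\calA$, equation \eqref{source} has a unique solution $u[f]\in L^4(\bbR\times\bbC)$. If $a$ is finite, this follows from Lemma \ref{lemma:dense} and Proposition \ref{prop:exist}. If $a=-\infty$, we first solve on an interval $(-\infty,a')$ on which $f$ is small. For $t>a'$, the function $f+\Gamma(1_{t<a'}\calN(u))$ is an $L^4$ solution of the linear equation, and the previous case applies. We will prove:

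\begin{proposition}
\label{prop:uniform}
For every $A<\infty$,
\[
\beta(A):=\sup\left\{\norm{u[f]}_4:\ f\in\calA,\ \norm f_4\le A\right\}<\infty.
\]
\end{proposition}

With no bound on the mass, the usual local smoothing estimate is not available. The following lemma, proved in Appendix \ref{sec:compact}, takes its place.

\begin{lemma}
\label{lemma:compact}
Let $f_n$ be bounded in $L^4(\bbR\times\bbC)$. Suppose that $f_n=0$ for $t<a_n$ and $(i\partial_t+\Box)f_n=H_n$ for $t>a_n$, where $a_n\in[-\infty,\infty)$ and $H_n$ is bounded in $L^{4/3}$. Then a subsequence converges in $L^p_{\mathrm{loc}}(\bbR\times\bbC)$ for every $p<4$.
\end{lemma}

We also need the refined Strichartz inequality for the saddle, due to Rogers and Vargas \cite{RV}. We use it in the form proved by Dodson, Marzuola, Pausader, and Spirn \cite[\S4.1]{DMPS}:
\begin{equation}
\label{refined}
\norm\phi_X\lesssim\norm\phi_2^{20/21}\Big(\sup_R|R|^{-1/2}\norm{S(t)P_R\phi}_{L^\infty(\bbR\times\bbC)}\Big)^{1/21}.
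\end{equation}
Here $R$ ranges over rectangles with sides parallel to the axes of the coordinates $\xi_\pm=\xi_1\pm\xi_2$. The symbol of the multiplier $P_R$ is a fixed smooth bump, translated and dilated in these coordinates to fit $R$.

For $\lambda>0$, let $B_\lambda$ be composition with the linear map which multiplies $x_1+x_2$ by $\lambda$ and $x_1-x_2$ by $1/\lambda$. It preserves $\calA$ and the $L^4$ norm. Each value of $|R|^{-1/2}S(t)P_R\phi$ is the inner product of $\phi$ with $(\gamma B_\lambda\Psi)(0)$ for some $\gamma\in G$ and $\lambda>0$, where $\Psi$ is a fixed linear solution with Schwartz data. The maps $B_\lambda$ are not symmetries of \eqref{DSII}. In fact $E_\lambda=B_\lambda^{-1}EB_\lambda$ has the symbol
\[
\frac{-4\xi_+\xi_-}{\lambda^2\xi_+^2+\lambda^{-2}\xi_-^2},
\]
so by dominated convergence
\begin{equation}
\label{null}
E_\lambda\to0\ \text{ strongly on }L^2\quad\text{as }\lambda\to0\text{ or }\lambda\to\infty.
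\end{equation}

\begin{lemma}
\label{lemma:inverse}
Let $f_n\in\calA$ be bounded in $L^4$, and suppose that $\inf_n\norm{\Gamma\calN(f_n)}_4>0$. Then there are $\gamma_n\in G$ such that a subsequence of $\gamma_n^{-1}f_n$ has a nonzero limit in $L^2_{\mathrm{loc}}(\bbR\times\bbC)$.
\end{lemma}

\begin{proof}
In this proof $c$ denotes various positive constants independent of $n$. The functions $H_n=\calN(f_n)$ are bounded in $L^{4/3}$. Divide the time axis into $m$ intervals $(t_j,t_{j+1})$ on which the integrals of $|H_n|^{4/3}$ are equal. On the $j$th interval,
\[
\Gamma H_n=iS(t)\phi_{n,j}+\Gamma\left(1_{(t_j,t_{j+1})}H_n\right),\qquad
\phi_{n,j}=\int_{-\infty}^{t_j}S(-s)H_n(s)\,ds.
\]
By \eqref{strichartz}, the $\phi_{n,j}$ are bounded in $L^2$, and
\[
\norm{\Gamma H_n}_4^4\lesssim\sum_j\norm{\phi_{n,j}}_X^4+m^{-2}\norm{H_n}_{4/3}^4.
\]
Fixing $m$ large, we find for each $n$ an index $j$ with $\norm{\phi_{n,j}}_X\ge c$. Write $T_n=t_j$. By \eqref{refined} there are $\gamma_n\in G$ and $\lambda_n>0$ such that
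\[
\left|\iint_{t<T_n}H_n\,\overline{\gamma_nB_{\lambda_n}\Psi}\,dA\,dt\right|\ge c.
\]
This remains true if we replace $\Psi$ by a function $\psi\in C_0^\infty(\bbR\times\bbC)$ close to it in $L^4$. Since $E$ is symmetric, the integral then equals
\[
\iint_{t<T_n}|f_n|^2\,E\left(f_n\overline{\gamma_nB_{\lambda_n}\psi}\right)dA\,dt.
\]
Put $\tilde f_n=B_{\lambda_n}^{-1}\gamma_n^{-1}f_n\in\calA$. The Cauchy-Schwarz inequality and a change of variables give $\|E_{\lambda_n}(\tilde f_n\overline\psi)\|_2\ge c$.

By Lemma \ref{lemma:compact} we may assume that $\tilde f_n\to\tilde f$ in $L^2_{\mathrm{loc}}$. The operators $E_\lambda$ are uniformly bounded on $L^2$, so $\|E_{\lambda_n}(\tilde f\,\overline\psi)\|_2\ge c$ for large $n$. Hence $\tilde f\ne0$, and by \eqref{null} a subsequence of $\lambda_n$ has a limit $\lambda\in(0,\infty)$. Along it, $\gamma_n^{-1}f_n\to B_\lambda\tilde f\ne0$.
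\end{proof}

\begin{lemma}
\label{lemma:decouple}
Let $u\in L^4(\bbR\times\bbC)$. Let $w_n$ be bounded in $L^4$ and tend to zero in $L^p_{\mathrm{loc}}$ for every $p<4$. Then
\[
\norm{\calN(u+w_n)-\calN(u)-\calN(w_n)}_{4/3}\to0.
\]
\end{lemma}

\begin{proof}
By \eqref{cubic} we may assume that $u\in C_0^\infty$. The difference equals
\[
w_nE|u|^2+2(u+w_n)E\Real(\overline uw_n)+u\,E|w_n|^2.
\]
The first term tends to zero in $L^{4/3}$, as one sees by approximating $E|u|^2$ in $L^2$ by test functions. The second tends to zero because $\norm{uw_n}_2\to0$.

In the third term, split $|w_n|^2$ into its parts on $|z|\le\rho$ and on $|z|>\rho$. On bounded time intervals the inner part tends to zero in $L^{4/3}$, and $E$ is bounded on $L^{4/3}$. The kernel of $E$ is $O(|z|^{-2})$ away from the origin. For large $\rho$, the image of the outer part is therefore $O(\rho^{-1}\norm{w_n(t)}_4^2)$ on the support of $u$. Let $n\to\infty$ and then $\rho\to\infty$.
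\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:uniform}]
By Lemma \ref{lemma:stable}, $\beta(\delta(0))\le1$. Suppose that $A_c=\sup\{A:\beta(A)<\infty\}$ is finite. Then there are $f_n\in\calA$ with
\begin{equation}
\label{bad}
\limsup\norm{f_n}_4\le A_c,\qquad\norm{u[f_n]}_4\to\infty.
\end{equation}
We pass to subsequences freely. The function $f_n$ itself solves \eqref{source} with source $f_n-\Gamma\calN(f_n)$. By Lemma \ref{lemma:stable}(ii) and \eqref{bad}, the norms $\norm{\Gamma\calN(f_n)}_4$ must stay away from zero for large $n$.

Since $u[\gamma f]=\gamma u[f]$ for $\gamma\in G$, Lemma \ref{lemma:inverse} allows us to assume that $f_n\to f\ne0$ in $L^2_{\mathrm{loc}}$. We may assume that the initial times $a_n$ have a limit $a$, and $a<\infty$ because $f\ne0$. If $a$ is finite, we translate in time by $a_n-a$ so that $a_n=a$. This does not change the limit $f$. We may also assume that $f_n\to f$ almost everywhere.

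In either case $f\in\calA$. The functions $g_n=f_n-1_{t>a_n}f$ also belong to $\calA$, and
\begin{equation}
\label{split}
\norm{f_n-f-g_n}_4\to0,\qquad g_n\rightharpoonup0\ \text{ in }L^4.
\end{equation}
By the Brezis-Lieb lemma \cite{BL},
\[
\limsup\norm{g_n}_4^4\le A_c^4-\norm f_4^4<A_c^4.
\]
By the definition of $A_c$, the solutions $w_n=u[g_n]$ are bounded in $L^4$.

They vanish for $t<a_n$ and satisfy $(i\partial_t+\Box)w_n=-\calN(w_n)$ for $t>a_n$. By Lemma \ref{lemma:compact}, $w_n\to w$ in $L^p_{\mathrm{loc}}$ for every $p<4$, with $w\in L^4$. Then $E|w_n|^2\rightharpoonup E|w|^2$ in $L^2$, and so $\calN(w_n)\rightharpoonup\calN(w)$ in $L^{4/3}$. Taking weak limits in \eqref{source} gives $w=\Gamma\calN(w)$. By uniqueness, $w=0$.

Now Lemma \ref{lemma:decouple} and \eqref{split} show that the bounded sequence $u[f]+w_n$ solves \eqref{source} with sources that differ from $f_n$ by $o(1)$ in $L^4$. By Lemma \ref{lemma:stable}(ii), $u[f_n]$ is bounded in $L^4$. This contradicts \eqref{bad}.
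\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Necessity was shown in the introduction. For the other statements, time reversal allows us to treat the two halves of $I$ separately, so let $I=[0,T]$ or $I=[0,\infty)$. If $\norm{u_0}_{X(I)}\le A$, then Propositions \ref{prop:exist} and \ref{prop:uniform}, together with Lemma \ref{lemma:conformal}(i) when $I$ is bounded, give a solution with $\norm u_4\le\beta(A)$. Lemma \ref{lemma:stable}(i) gives uniqueness and bounds the first term in \eqref{main.est}. The bound for the second term and the continuity of $u(t)-S(t)u_0$ then follow from \eqref{strichartz} and \eqref{cubic}.
\end{proof}

\section{Scattering Transforms and Large-Time Asymptotics}
\label{sec:maps}

In this section we deduce Theorems \ref{thm:lip} and \ref{thm:asy} from Theorem \ref{thm:global}.

\begin{lemma}
\label{lemma:isometry}
Complex conjugation, $S(t)$, $\calF$, and multiplication by $e^{4ith}$ are isometries of $X$ onto itself.
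\end{lemma}

\begin{proof}
The first two correspond to time reversal and time translation. For $f\in\calS(\bbC)$ and $s=1/(16t)$, formula \eqref{fresnel} gives
\[
\norm{S(t)f}_4^4=(4t)^{-2}\norm{\calF^{-1}\left(e^{4ish}f\right)}_4^4=\left|\frac{ds}{dt}\right|\norm{S(s)\calF^{-1}f}_4^4.
\]
We used here that $\calF$ and $\calF^{-1}$ differ by a reflection. Integrating in $t$ gives $\norm f_X=\norm{\calF^{-1}f}_X$, and the claim for $\calF$ follows from Lemma \ref{lemma:dense}. Finally, $e^{4ith}=\calF S(t)\calF^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:lip} and \ref{thm:asy}]
For $u_0\in X$, with solution $u$, define
\[
\Omega_\pm u_0=u_0+i\int_0^{\pm\infty}S(-s)\calN(u(s))\,ds.
\]
By \eqref{strichartz} the integrals converge in $L^2$. By \eqref{cubic} and \eqref{main.est}, the maps $u_0\mapsto\Omega_\pm u_0-u_0$ are Lipschitz continuous from bounded subsets of $X$ into $L^2$, and hence into $X$.

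On $\calS(\bbC)$ we have $\calF\Omega_+=\calF\Omega_-=\calR$ by Proposition \ref{prop:known}(ii). By density, $\Omega_+=\Omega_-$ on $X$, and $\calF\Omega_+$ is the unique continuous extension of $\calR$. We extend $\calI$ by the formula $\calI r=\overline{\calR\overline r}$. By Lemma \ref{lemma:isometry}, both maps have the stated Lipschitz properties. The map $u_0\mapsto u(t)$ is continuous on $X$ by \eqref{main.est}. Formula \eqref{ISM} and the identities $\calI\circ\calR=\calR\circ\calI=\mathrm{id}$ therefore extend from $\calS(\bbC)$ to $X$. This proves Theorem \ref{thm:lip}.

Since $v(t)=S(t)\Omega_\pm u_0$, we have
\[
u(t)-v(t)=-i\int_t^{\pm\infty}S(t-s)\calN(u(s))\,ds.
\]
The $L^2$ norm of the right-hand side is at most a constant times the cube of the $L^4$ norm of $u$ between the times $t$ and $\pm\infty$. This tends to zero as $t\to\pm\infty$, which proves Theorem \ref{thm:asy}.
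\end{proof}

\appendix

\section{Local Compactness}
\label{sec:compact}

In this appendix we prove Lemma \ref{lemma:compact} by means of a Morawetz identity. We may assume that $a_n\to a\in[-\infty,\infty]$ and that $\norm{f_n}_4+\norm{H_n}_{4/3}\le1$. In view of the $L^4$ bound, it is enough to find a subsequence which converges locally in measure. On compact subsets of $\{t<a\}$ the functions eventually vanish. It therefore suffices to prove precompactness in $L^2_{\mathrm{loc}}(J\times\bbC)$, where $J$ is a bounded open interval on which all the equations hold.

For fixed $N$, the equation and Bernstein's inequality show that $(f_n)_{\le N}$ is bounded in $W^{1,4/3}_{\mathrm{loc}}(J\times\bbC)$. By the Rellich-Kondrachov theorem in three dimensions, it is precompact in $L^2_{\mathrm{loc}}$. It remains to show that $f_n-(f_n)_{\le N}\to0$ in $L^2_{\mathrm{loc}}$ as $N\to\infty$, uniformly in $n$.

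We drop the index $n$. For $L>N\ge1$ and $l\in\{1,2\}$, let
\[
g=\partial_l\Delta^{-1}(f_{\le L}-f_{\le N}),\qquad \tilde H=\partial_l\Delta^{-1}(H_{\le L}-H_{\le N}).
\]
Then $(i\partial_t+\Box)g=\tilde H$. Summing over dyadic pieces and using the boundedness of the Riesz transforms, we have
\begin{equation}
\label{g.bounds}
\norm g_4+\|\tilde H\|_{4/3}\lesssim N^{-1},\qquad\norm{\nabla g}_4+\|\nabla\tilde H\|_{4/3}\lesssim1.
\end{equation}
The function $g$ is smooth in $x$ and absolutely continuous in $t$. With $D_1=\partial_1$ and $D_2=-\partial_2$, a direct computation gives
\begin{align*}
\partial_t\Imag(\overline gD_jg)&=\sum_m\partial_m\left[\tfrac12D_mD_j|g|^2-2\Real\left(D_m\overline g\,D_jg\right)\right]\\
&\quad+\Real\left(\overline{\tilde H}D_jg-\overline gD_j\tilde H\right).
\end{align*}
Let $\chi\in C_0^\infty(J)$ and $\eta\in C_0^\infty(\bbC)$ be nonnegative, and put $V(x)=\eta(x)x/\langle x\rangle$, where $\langle x\rangle=(1+|x|^2)^{1/2}$. We multiply the identity by $\chi(t)V_j(x)$, sum over $j$, and integrate by parts. Apart from the term quadratic in $\nabla g$, each term contains an undifferentiated factor $g$ or $\tilde H$. By \eqref{g.bounds},
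\[
\Big|\iint\chi\sum_{j,m}\partial_mV_j\,\Real\left(D_m\overline g\,D_jg\right)dA\,dt\Big|\le\frac{C_{\chi,\eta}}N.
\]
The Jacobian matrix of $x/\langle x\rangle$ is symmetric and bounded below by $\langle x\rangle^{-3}$. The sum is therefore at least $(\eta\langle x\rangle^{-3}-|\nabla\eta|)|\nabla g|^2$. Using \eqref{g.bounds} once more, we obtain
\[
\iint\chi\eta\langle x\rangle^{-3}|\nabla g|^2\,dA\,dt\le C\norm\chi_2\norm{\nabla\eta}_2+\frac{C_{\chi,\eta}}N.
\]
The sum of $\partial_lg$ over the two choices of $l$ is $f_{\le L}-f_{\le N}$. Letting $L\to\infty$, we get the same bound with $f-f_{\le N}$ in place of $\nabla g$.

In two dimensions, a logarithmic cutoff gives functions $\eta$ which equal $1$ on any prescribed disc and have $\norm{\nabla\eta}_2$ as small as we wish. Choosing first $\eta$ and then $N$ completes the proof. \qed

\end{document}
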